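\documentclass[a4paper]{article}

\usepackage[T1]{fontenc}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\renewcommand{\O}{\mathcal{O}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\Xb}{\overline{X}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\Wr}{Wr}

\title{A quadratic Severi inequality\\ and the surfaces close to the Severi lines}
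\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $X$ be a minimal surface of general type and maximal Albanese dimension with irregularity $q\geq 3$. We prove that $K_X^2\geq 4\chi(\O_X)+(q-2)^2$ unless $X$ is fibred over a curve of genus greater than $q/2$. In the absence of such a fibration, equality characterizes the products of two curves of the same genus. No bound on $K_X^2/\chi(\O_X)$ is assumed.

As an application, for $q\geq 7$ we remove the hypothesis $K_X^2<\frac92\chi(\O_X)$ from Conti's classification of the surfaces with $K_X^2=4\chi(\O_X)+4(q-2)$. For $q\geq 11$ we describe the surfaces between this line and the line $K_X^2=4\chi(\O_X)+8(q-2)$, and we show that the optimal constant in Conti's gap theorem is $\frac{28}{5}$ rather than $\frac92$.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $X$ be a minimal surface of general type whose Albanese map has two-dimensional image, and let $q$ be its irregularity. We study how the number
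\[
\delta(X)=K_X^2-4\chi(\O_X)
\]
grows with $q$, and what $X$ looks like when this number is small.

The Severi inequality $\delta(X)\geq 0$ was proved by Manetti \cite{Ma} for $K_X$ ample and by Pardini \cite{Pa} in general. Equality forces $q=2$ \cite{BPS,LZ}. Mendes Lopes and Pardini \cite{MP} obtained $\delta(X)\geq\frac{10}{3}q-8$ for $K_X$ ample and $q\geq5$. Under the assumption
\begin{equation}\label{slope}
K_X^2<\tfrac92\chi(\O_X),
\end{equation}
Lu and Zuo \cite{LZ} proved $\delta(X)\geq 4(q-2)$. Still assuming \eqref{slope}, Conti \cite{Co} showed that for $q\geq 3$ the surfaces on the Severi line $\delta(X)=4(q-2)$ are double covers of product elliptic surfaces, and that all other surfaces satisfy $\delta(X)\geq 8(q-2)$.

Very recently Du, Ling and L\"u \cite{DLL}, building on \cite{DL}, settled a conjecture of Manetti. They proved without \eqref{slope} that $\delta(X)\geq 4(q-2)$, except for products with a factor of genus $2$ and symmetric squares of curves of genus $3$. These bounds are all linear in $q$, and they do not describe the surfaces above the Severi line once \eqref{slope} is dropped.

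Our main result is that the true bound is quadratic, unless most of the irregularity comes from a single curve.

\begin{theorem}\label{main}
Let $X$ be a minimal surface of general type and maximal Albanese dimension with $q\geq 3$. If $X$ has no fibration over a curve of genus greater than $q/2$, then
\[
K_X^2\geq 4\chi(\O_X)+(q-2)^2,
\]
and equality holds if and only if $X$ is the product of two curves of genus $q/2$.
\end{theorem}

Neither the bound nor the threshold $q/2$ can be improved (Example \ref{exprod}). The excluded surfaces are governed by an inequality of Xiao, and the two results together give one sharp inequality for each genus. The case $g=2$ below is the inequality conjectured by Manetti and proved in \cite{DLL}.

\begin{corollary}\label{lines}
Let $X$ be a minimal surface of general type and maximal Albanese dimension, and let $2\leq g\leq q/2$. If $X$ has no fibration with fibres of genus less than $g$, then
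\[
K_X^2\geq 4\chi(\O_X)+4(g-1)(q-g-1),
\]
with equality if and only if $X$ is a product of curves of genera $g$ and $q-g$.
\end{corollary}

Our second theorem says what becomes of the results of \cite{Co} without \eqref{slope}. The fibrations $S(E,d)$ in the statement are recalled in Theorem \ref{xiao}.

\begin{theorem}\label{near}
Let $X$ be a minimal surface of general type and maximal Albanese dimension.
\begin{enumerate}
\item Let $q\geq 7$. Then $\delta(X)=4(q-2)$ if and only if the canonical model of $X$ is a double cover of $C\times E$, with $g(C)=q-1$ and $g(E)=1$, whose branch divisor has at most negligible singularities and lies in $|2(C\times\{0\})+2(D\times E)|$ for some divisor $D$ on $C$ with $\deg D\geq 0$. The value $\delta(X)=4(q-2)+1$ does not occur, and every larger value does.
\item Let $q\geq 11$ and $4(q-2)<\delta(X)<8(q-2)$. Then either $X$ is birational to the pull-back of some $S(E,d)$, $d\geq 3$, to a curve of genus $q-1$, or $X$ has a fibration of genus $3$ over a curve of genus $q-2$ or $q-3$. In both cases
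\[
K_X^2>\tfrac{28}{5}\chi(\O_X),
\]
and $\frac{28}{5}$ is the largest constant independent of $q$ for which this holds.
\end{enumerate}
\end{theorem}

For the surfaces on the Severi line, the existence of a fibration also follows from \cite{DLL}. Theorem \ref{main} holds for all $q\geq3$, but we do not attempt the classification for the small values of $q$ left out of Theorem \ref{near}.

To prove Theorem \ref{main} we study the jets at a point $x\in X$ of pluricanonical forms twisted by an element of $\Pic^0(X)$ that moves with $x$. This is modelled on the Wronskians of Arakelov \cite{Ar} and the divisors of Vojta \cite{Vo} in the theory of curves. Jets at one point bound $K_X^2$ from below. Jets at two colliding points give a divisor on $\mathbb{P}(\Omega_X^1)$ whose class brings in $2K_X^2-c_2(X)=3\delta(X)$, the intersection number used by Manetti. The difficulty is that $\Omega^1_X$ need not be nef. We overcome it with the difference map of $X\times X$, an idea taken from Du and Ling \cite{DL}, and with the Stein deformations of Bogomolov and de Oliveira \cite{BO}.

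\paragraph{Notation and conventions}
The ground field is $\mathbb{C}$. Throughout, $X$ is a minimal surface of general type and maximal Albanese dimension with $q\geq3$, and $a\colon X\to A$ is its Albanese map. We call $a$ \emph{birational} if it is birational onto its image. We write
\[
K=K_X,\quad \chi=\chi(\O_X),\quad \delta=\delta(X),\quad n=q-2,\quad s_2=K^2-c_2(X).
\]
By Noether's formula, $s_2=2(K^2-6\chi)$ and $3\delta=K^2+s_2$. A fibration is a morphism with connected fibres onto a smooth curve, and its genus is that of a general fibre. The diagonal of $X\times X$ is $\Delta$, with ideal sheaf $I$. Local rings and germs are analytic.

\section{Preliminaries}

We first collect the results that we quote, and then prove three lemmas needed in Section \ref{secsev}.

\subsection{Fibrations}

Let $f\colon X\to B$ be a fibration of genus $g$ over a curve of genus $b$. By \cite{Be},
\begin{equation}\label{beau}
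q\leq g+b,
\end{equation}
with equality only if $X$ is the product of $B$ and a fibre. Put $K_f^2=K^2-8(g-1)(b-1)$ and $\chi_f=\chi-(g-1)(b-1)$. Since $X$ has maximal Albanese dimension we have $q>b$, and so $K_f^2\geq 4\chi_f$ by \cite{X2}. Hence
\begin{equation}\label{fib}
\delta=K_f^2-4\chi_f+4(g-1)(b-1)\geq 4(g-1)(b-1).
\end{equation}

If $g=2$ and $q=b+1$, the fixed part of the Jacobians of the fibres is an elliptic curve $E$. The general fibre has a natural map onto $E$, of some degree $d\geq2$, and $f$ is said to be of type $(E,d)$.

\begin{theorem}[{\cite[\S3]{X1}}]\label{xiao}
For $d\geq3$ there is a semistable fibration $S(E,d)\to X(d)$ of type $(E,d)$ over the modular curve of level $d$, with $K_f^2=(7-\frac6d)\chi_f>0$. Every relatively minimal fibration of type $(E,d)$ is birational to its pull-back under a non-constant map $B\to X(d)$. For $d=3$ the base is $\mathbb{P}^1$ and $(K_f^2,\chi_f)=(5,1)$.
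\end{theorem}

\subsection{Coverings and the Albanese map}

Suppose that $X$ is birational to a double cover of a smooth surface $Y$ with $K_Y$ nef, branched over a reduced divisor $R\in|2L|$. The canonical resolution \cite[V.22]{BHPV} gives
\begin{equation}\label{double}
\delta(X)\geq 2\delta(Y)+K_Y\cdot R.
\end{equation}
Equality holds if $K_Y+L$ is nef and the singularities of $R$ are negligible, that is, of type $ADE$. We also use the following results.

\begin{theorem}\label{known}\leavevmode
\begin{enumerate}
\item \textup{\cite[Theorem 3.1]{LZ}} If $K^2<\frac92\chi$, then $a$ is composed with an involution.
\item \textup{\cite[Theorem 1.1 and Proposition 4.3]{DL}} Suppose that $a$ is birational. Then $s_2\geq 4(q-3)$, and for $q\geq4$ equality holds only for a product of curves of genera $2$ and $q-2$. If $X$ has a fibration of genus $g$ over a curve of genus $b\geq2$, then $s_2\geq4(g-1)(b-1)$.
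\item \textup{\cite[Lemmas 2.2 and 2.3]{DLL}} Let $X\dashrightarrow T$ be a dominant map of degree $d\geq2$ to a minimal surface of general type. There are integers $u,v$ with $0\leq u\leq K^2-dK_T^2$ and $0\leq v\leq(d-2)u$ such that
\[
4\bigl(\chi-d\chi(\O_T)\bigr)\leq u-v+\frac{u^2+v^2}{dK_T^2}.
\]
\end{enumerate}
\end{theorem}

\subsection{Picard bundles}

Let $\hat A=\Pic^0(X)$, and let $\mathcal P$ be the pull-back to $X\times\hat A$ of the Poincar\'e bundle of $A\times\hat A$. For $m\geq2$ the spaces $H^0(X,mK+\alpha)$, $\alpha\in\hat A$, are the fibres of a vector bundle $\mathcal E_m$ on $\hat A$, the direct image of $\O_X(mK)\otimes\mathcal P$. Its rank is $r_m=\chi+\binom m2K^2$.

\begin{lemma}\label{picard}
There is a class $\theta\in H^2(X,\mathbb{Q})$ with $K\cdot\theta=q$ and, for every sufficiently divisible integer $s$, a morphism $\psi_s\colon X\to\hat A$ such that
\[
c_1(\psi_s^*\mathcal E_m)=-\bigl(m-\tfrac12\bigr)s^2\theta,\qquad c_1\bigl((\mathrm{id},\psi_s)^*\mathcal P\bigr)=-2s\theta .
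\]
\end{lemma}

\begin{proof}
As $K$ is nef and big, $(e,f)\mapsto e\cup f\cup K$ is a polarization of $H^1(X,\mathbb{Q})$. Choose a symplectic basis $e_1,f_1,\dots,e_q,f_q$ and put $\theta=\sum e_jf_j$, so that $K\cdot\theta=q$. Write $c_1(\mathcal P)=\sum(e_j\otimes e_j^*+f_j\otimes f_j^*)$, where $e_j^*,f_j^*$ is the dual basis of $H^1(\hat A,\mathbb{Q})$. Grothendieck--Riemann--Roch gives $c_1(\mathcal E_m)=-(m-\frac12)\sum e_j^*f_j^*$.

The map $e_j^*\mapsto-f_j$, $f_j^*\mapsto e_j$ is induced by the polarization, so it is a morphism of Hodge structures. For divisible $s$, its multiple by $s$ comes from a homomorphism $A\to\hat A$. Let $\psi_s$ be the composition of this homomorphism with $a$. Both formulas follow by substitution.
\end{proof}

\subsection{Curves through a general point}

Given $x\in X$ and a tangent direction $v$ at $x$, blow up $x$ and then the infinitely near point $v$. Let $G_1,G_2$ be the total transforms of the two exceptional curves. Let $\phi$ be the least value of $2g-2$ over all fibrations of $X$, where $g$ is the genus, and put $\phi=\infty$ if there is no fibration.

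The next lemma uses the differentiation argument of Ein and Lazarsfeld \cite{EL}, refined as in \cite{Ba,KSS}. Its first half is essentially known (see also \cite{HK}).

\begin{lemma}\label{seshadri}
For very general $(x,v)$ the classes $K-\varepsilon G_1$ and $K-\tau(G_1+G_2)$ are nef, where
\[
\varepsilon=\min\Bigl\{\phi,\sqrt{\tfrac78K^2}\Bigr\},\qquad\tau=\min\Bigl\{\phi,\sqrt{\tfrac{15}{32}K^2}\Bigr\}.
\]
\end{lemma}

\begin{proof}
We need only test the strict transforms of irreducible curves $C$ through $x$. Let $m_1\geq m_2\geq0$ be the multiplicities of $C$ at $x$ and $v$, and put $\nu=m_1+m_2$. Since $(K\cdot C)^2\geq K^2C^2$, it suffices to show that either $\nu=1$ and $C$ is numerically a fibre of a fibration, or
\begin{equation}\label{selfint}
C^2\geq\tfrac78m_1^2\quad\text{and}\quad C^2\geq\tfrac{15}{32}\nu^2 .
\end{equation}

The triple $(C,x,v)$ moves in an irreducible family with constant multiplicities which dominates the projectivized tangent bundle of $X$. The claim is numerical, so we may assume that the family is \'etale over this bundle and that our triple is a general member. The kernel of the characteristic map to $H^0(\O_C(C))$ is then the tangent space to the locus along which the curve is constant.

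Take coordinates $z_1,z_2$ at $x$ with $v$ tangent to $z_2=0$. The family has local parameters $c_1,c_2,c_3$, where $(c_1,c_2)$ is the marked point and $c_3$ is the slope of the marked direction. Its equation has the form $\Phi(\xi,\eta;c)=0$, with $\xi=z_1-c_1$ and $\eta=z_2-c_2-c_3\xi$. Here $\Phi$ lies in the ideal
\[
\mathfrak a=(\xi^i\eta^j\ :\ i+j\geq m_1,\ i+2j\geq\nu),
\]
because $i+j$ and $i+2j$ are the orders of $\xi^i\eta^j$ along the two exceptional curves. Differentiation in $c_1,c_2,c_3$ at $c=0$ gives sections $\sigma_1,\sigma_2,\sigma_3$ of $\O_C(C)$, congruent modulo $\mathfrak a$ to $-\Phi_\xi$, $-\Phi_\eta$, $-\xi\Phi_\eta$. The normalization of $C$ is irrational, so a line bundle on it with two independent sections has degree at least $2$.

Let $m_1\geq2$. A reduced curve has finitely many singular points, with finitely many tangents at each. Hence $\sigma_1,\sigma_2$ are independent, and all three sections are independent if $m_2\geq1$. As $\sigma_1,\sigma_2$ vanish on $(m_1-1)G_1$, we get
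\[
C^2\geq m_1(m_1-1)+2=\tfrac78m_1^2+\tfrac18(m_1-4)^2 .
\]
This proves \eqref{selfint} if $m_2=0$. If $m_2\geq1$ we also use $\sigma_1,\sigma_3$, which vanish on $(m_1-1)G_1+m_2G_2$. They give
\[
C^2\geq m_1(m_1-1)+m_2^2+2\geq\tfrac12\nu(\nu-1)+2=\tfrac{15}{32}\nu^2+\tfrac1{32}(\nu-8)^2 .
\]

If $m_1=m_2=1$, then $\sigma_2$ and $\sigma_3$ have orders $0$ and $1$ at $x$, so $C^2\geq2$ and \eqref{selfint} holds. Finally let $\nu=1$. Then \eqref{selfint} holds unless $C^2=0$, and a moving irreducible curve with $C^2=0$ is a fibre of a fibration.
\end{proof}

\subsection{Deformations of a minimal resolution}\label{secdef}

Let $X\xrightarrow{\pi}\Xb\xrightarrow{\bar a}A$ be the Stein factorization of $a$. Since $X$ is minimal, $\pi$ is the minimal resolution of the normal surface $\Xb$. Let $p$ be a singular point of $\Xb$ and put $\Gamma=\pi^{-1}(p)$.

\begin{theorem}[Bogomolov--de Oliveira \cite{BO}]\label{stein}
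There are a neighbourhood $U$ of $\Gamma$ in $X$, a holomorphic submersion $\U\to\mathbb{D}$ onto a disc with central fibre $U$, and a proper holomorphic map $\U\to\mathcal Z$ which contracts $\Gamma$ to a point and is an isomorphism elsewhere.
\end{theorem}

The usual formulation is that a strictly pseudoconvex surface without $(-1)$-curves has small deformations which are Stein. We recall how the form above arises. Laufer's versal deformation of $U$ \cite{La} is a $1$-convex map over a smooth base. It therefore has a relative Remmert reduction \cite{KS}, and the fibres containing a compact curve lie over an analytic subset of the base.

This subset is proper. Indeed, let $C$ be an irreducible compact curve of geometric genus $g$ in a nearby fibre $U'$, and let $N$ be the normal sheaf of its normalization map. We have $K_{U'}\cdot C\geq0$ by specialization and $K_{U'}\cdot C\geq 2g-1$ by adjunction, so $\chi(N)=g-1-K_{U'}\cdot C<0$. As $H^1(T_{U'})\to H^1(N)$ is onto and versality is open, $C$ cannot deform equisingularly in all directions. One takes a disc meeting the analytic subset only at the origin.

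We fix such a family for each $p$. For a coherent sheaf $\G$ defined near $\Gamma$, let $\HH^i(\G)$ be the direct limit of its cohomology groups over the neighbourhoods of $\Gamma$. For a sheaf on $U$ this is the stalk $(R^i\pi_*\G)_p$.

\begin{lemma}\label{extend}
Let $\G$ be a coherent sheaf near $\Gamma$ in $\U$, flat over $\mathbb{D}$. Then the image of $\HH^0(\G)\to\HH^0(\G|_U)$ has codimension $\dim\HH^1(\G|_U)$. In particular:
\begin{enumerate}
\item for $m\geq1$, every element of $\HH^0(\O_U(mK))$ extends to $\HH^0(\omega_{\U/\mathbb{D}}^{\otimes m})$;
\item there is an ideal $\mathfrak c_p\subset\O_{\Xb,p}$ of finite colength whose elements all extend to $\HH^0(\O_\U)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The groups $\HH^i(\G)$ are stalks of higher direct images under $\U\to\mathcal Z$. Hence $\HH^1(\G)$ is finite-dimensional and $\HH^2(\G)=0$. Consider multiplication by the coordinate of $\mathbb{D}$ on $\HH^1(\G)$. Its kernel is the cokernel of the restriction map, and its cokernel is $\HH^1(\G|_U)$. These have the same dimension.

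Part 1 follows, because $R^1\pi_*\O_X(mK)=0$ by Kawamata--Viehweg vanishing. The functions that extend form a subalgebra of finite codimension of $\O_{\Xb,p}$, and we let $\mathfrak c_p$ be its conductor.
\end{proof}

\section{Examples}

The following examples show that our statements are sharp.

\begin{example}[Products]\label{exprod}
A product of curves of genera $g$ and $q-g$, with $2\leq g\leq q/2$, has
\[
\delta=4(g-1)(q-g-1)=(q-2)^2-(q-2g)^2 .
\]
Every curve on it dominates one of the factors, so it has no fibration of genus less than $g$, and it gives equality in Corollary \ref{lines}. For $g=q/2$, \eqref{fib} then excludes fibrations over curves of genus greater than $q/2$, and we have equality in Theorem \ref{main}. For $g<q/2$ we have $\delta<(q-2)^2$, so the threshold $q/2$ cannot be raised.
\end{example}

\begin{example}[Pull-backs of $S(E,3)$]\label{exxiao}
Let $q\geq3$ and $k\geq2$. Choose a curve $C$ of genus $q-1$ with a map of degree $k$ onto $\mathbb{P}^1$, and let $X\to C$ be the relatively minimal model of the pull-back of $S(E,3)$. By semistability $(K_f^2,\chi_f)=(5k,k)$. The surface $X$ is minimal, of general type and of maximal Albanese dimension, and it has irregularity $q$. Its invariants are
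\[
K^2=8(q-2)+5k,\qquad\chi=q-2+k,\qquad\delta=4(q-2)+k .
\]
Thus every value $\delta\geq4(q-2)+2$ occurs. For $k=4(q-2)-1$ we have $\delta=8(q-2)-1$, and $K^2/\chi$ tends to $\frac{28}5$ as $q\to\infty$.
\end{example}

\section{Severi type inequalities}\label{secsev}

Here we bound $K^2$ and $\delta$ in terms of the local positivity of $K$. The two bounds are Propositions \ref{one} and \ref{two}.

\subsection{Jets at one point}

\begin{proposition}\label{one}
Suppose that $K-\varepsilon G_1$ is nef for some point $x$ and some $0<\varepsilon<\sqrt{K^2}$. Then $K^2\geq\varepsilon(3n-\varepsilon)$.
\end{proposition}

\begin{proof}
Put $J=\int_0^\infty\vol(K-yG_1)\,dy$. For $y\leq\varepsilon$ the integrand is $K^2-y^2$. Intersecting with $K-\varepsilon G_1$ and using the Hodge index theorem, we see that it is at most $(K^2-y\varepsilon)^2/(K^2-\varepsilon^2)$ for $\varepsilon\leq y\leq K^2/\varepsilon$, and zero afterwards. Therefore
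\begin{equation}\label{Jup}
J\leq\frac{K^2}{3}\Bigl(\varepsilon+\frac{K^2}{\varepsilon}\Bigr).
\end{equation}

Let $m$ be large and divisible, $s=mK^2/2$ and $\V=\psi_s^*\mathcal E_m$. Then $\V=p_{1*}\mathcal M$, where $\mathcal M$ is the line bundle on $X\times X$ obtained from $\O_X(mK)\otimes\mathcal P$, with restriction $mK+\psi_s(z)$ to $\{z\}\times X$. By Lemma \ref{picard}, $\mathcal M|_\Delta\equiv mK-2s\theta$. The subsheaves $\V^k=p_{1*}(I^k\mathcal M)$ form a finite filtration of $\V$, and
\[
\V^k/\V^{k+1}\subset S^k\Omega^1_X\otimes\mathcal M|_\Delta .
\]
The bundle $\Omega^1_X$ is semistable with respect to $K$ \cite{En}. So are its symmetric powers, by restriction to a general pluricanonical curve of the canonical model \cite[Theorem 7.1.1]{HL}. Hence a nonzero $\V^k/\V^{k+1}$ has slope at most $\frac k2K^2+mK^2-2sq$. Adding degrees, we get
\begin{equation}\label{degrees}
-\bigl(m-\tfrac12\bigr)s^2q\leq\frac{K^2}2\sum_{k\geq1}\rk\V^k+r_m(mK^2-2sq).
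\end{equation}

Since $2K-\psi_s(x)$ is effective, semicontinuity gives
\[
\rk\V^k\leq h^0(mK+\psi_s(x)-kG_1)\leq h^0((m+2)K-kG_1).
\]
By dominated convergence, $\sum_{k\geq1}\rk\V^k\leq\frac12m^3J+o(m^3)$. Divide \eqref{degrees} by $m^3(K^2)^2/4$ and let $m\to\infty$. The result is $-q\leq J/K^2+2-2q$, that is, $J\geq nK^2$. Together with \eqref{Jup} this is the assertion.
\end{proof}

\subsection{Divisors through the diagonal}

Let $\LL$ be a line bundle on $X\times X$, and let $w$ be a section of $\LL$ vanishing along $\Delta$ to order exactly $k$. For a singular point $p$ of $\Xb$ we use the notation of Section \ref{secdef}, and we write $\tilde I$ for the ideal of the diagonal of $\U\times_{\mathbb{D}}\U$.

We call $w$ \emph{deformable} if the following holds for every $p$ and every $j>k$. Near $\Gamma\times\Gamma$ in $\U\times_{\mathbb{D}}\U$, there are a line bundle $\tilde\LL$ extending $\LL$ and a section $\tilde w$ of $\tilde I^k\tilde\LL$ whose restriction to $U\times U$ is congruent to $w$ modulo $I^j$.

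The leading term of $w$ defines a divisor on $\mathbb{P}(\Omega_X^1)$. The next inequality says that the square of the tautological class is non-negative on this divisor, as it would be if $\Omega^1_X$ were nef.

\begin{proposition}\label{diag}
If $a$ is birational and $w$ is deformable, then
\[
k\,s_2+K\cdot\LL|_\Delta\geq0 .
\]
\end{proposition}

\begin{proof}
Let $W$ be the divisor of $w$. For $j>k$ put $\F_j=\O_W/I^j\O_W$, regarded as a sheaf on $X$ through the first projection. Since $\bigoplus I^i/I^{i+1}=\bigoplus S^i\Omega^1_X$ is a sheaf of domains, the sequence
\begin{equation}\label{res}
0\to\LL^{-1}/I^{j-k}\LL^{-1}\xrightarrow{\ w\ }\O_{X\times X}/I^j\to\F_j\to0
\end{equation}
is exact. For a line bundle $N$ on $X$, Riemann--Roch gives
\[
\chi(S^i\Omega^1_X\otimes N)=\tfrac16i^3s_2+\tfrac12i^2K\cdot N+ci^2+O(i),
\]
with $c$ independent of $N$. It follows that
\[
\chi(\F_j)=\tfrac16j^3\bigl(k\,s_2+K\cdot\LL|_\Delta\bigr)+O(j^2),
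\]
and it suffices to prove $\chi(\F_j)\geq-O(j^2)$.

Let $\overline W$ be the scheme-theoretic image of $W$ in $\Xb\times\Xb$. Let $\bar I$ be the ideal of the diagonal of $\Xb\times\Xb$, and put $\overline\F_j=\O_{\overline W}/\bar I^j\O_{\overline W}$. The natural map $\rho_j\colon\overline\F_j\to\pi_*\F_j$ is an isomorphism away from the singular points of $\Xb$. In particular its image has the same $H^1$ as $\overline\F_j$. By the Leray spectral sequence,
\begin{equation}\label{leray}
\chi(\F_j)\geq-h^1(\overline\F_j)+\length(\coker\rho_j)-\length(R^1\pi_*\F_j).
\end{equation}

\emph{Step 1: $H^2(\Xb,\bar I^j/\bar I^{j+1})=0$ for $j\gg0$.}
Fix a polarization of $\Xb$. The sheaf of reflexive $1$-forms is generically generated by global sections, so its last Harder--Narasimhan quotient has slope $\geq0$. If the slope were $0$, this quotient would be trivial in codimension one. Then $\Xb$ would carry a nonzero vector field, which is impossible as $X$ is of general type. So the minimal slope is positive, and that of the $j$-th reflexive symmetric power tends to infinity with $j$. For $j\gg0$ there is therefore no nonzero map $\bar I^j/\bar I^{j+1}\to\omega_{\Xb}$, and we conclude by duality.

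\emph{Step 2: $h^1(\overline\F_j)=O(j^2)$.}
Consider the difference map
\[
\mu\colon\Xb\times\Xb\to A,\qquad\mu(x,y)=\bar a(x)-\bar a(y).
\]
As $\bar a$ is finite, the fibres of $\mu$ have dimension at most $2$. So $R^2\mu_*$ is right exact and commutes with restriction to a fibre. As $\bar a$ is also birational, the scheme $\mu^{-1}(0)$ agrees with the diagonal outside a subset of dimension at most $1$. Hence
\[
R^2\mu_*(\bar I^j)\otimes\mathbb{C}(0)\simeq H^2(\Xb,\bar I^j/\bar I^{j+1})=0\qquad(j\gg0).
\]
By Nakayama's lemma and right exactness, $R^2\mu_*(\bar I^j\O_{\overline W})$ vanishes near $0$. Thus the module $M=(R^1\mu_*\O_{\overline W})_0$ surjects onto $H^1(\overline\F_j)$.

If $\mathfrak m_0$ is the maximal ideal of $0\in A$, then $\mathfrak m_0\O_{\Xb\times\Xb}\subset\bar I$. So the surjection factors through $M/\mathfrak m_0^jM$. The module $M$ is supported on the locus over which $\overline W\to A$ has fibres of positive dimension. This locus has dimension at most $2$, because $\dim\overline W\leq3$. Hence $\length(M/\mathfrak m_0^jM)=O(j^2)$.

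\emph{Step 3: $\length(\coker\rho_j)\geq\length(R^1\pi_*\F_j)-O(j^2)$.}
We work at one singular point $p$. The sheaf $\F_j$ depends only on $w$ modulo $I^j$. So near $\Gamma$ it is the restriction to $U$ of
\[
\tilde\F_j=\coker\bigl(\tilde w\colon\tilde\LL^{-1}/\tilde I^{j-k}\tilde\LL^{-1}\to\O_{\U\times_{\mathbb{D}}\U}/\tilde I^j\bigr).
\]
This is the cokernel of a map of vector bundles on $\U$ whose restriction to $U$ is injective by \eqref{res}. Hence $\tilde\F_j$ is flat over $\mathbb{D}$ near $\Gamma$. By Lemma \ref{extend}, the elements of $(\pi_*\F_j)_p$ that extend to $\tilde\F_j$ form a subspace $P_j$ of codimension $\length(R^1\pi_*\F_j)_p$.

Put $R=\O_{\Xb,p}$ and $R'=\O_{\Xb\times\Xb,(p,p)}$. The map $R\otimes_{\mathbb{C}}R\to R'/\bar I^j$ is onto, so the image of $\mathfrak c_p\otimes\mathfrak c_p$ is an ideal of $R'/\bar I^j$. Its colength is $O(j^2)$, since $R'/(\mathfrak c_p\otimes\mathfrak c_p)R'$ has dimension at most $2$ and $\bar I$ generates an ideal of finite colength in it. All elements of $\mathfrak c_p\otimes\mathfrak c_p$ extend to $\U\times_{\mathbb{D}}\U$. So the image of $\rho_j$ at $p$ has a subspace of codimension $O(j^2)$ which is contained in $P_j$. This proves Step 3.

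By \eqref{leray}, Steps 2 and 3 give $\chi(\F_j)\geq-O(j^2)$.
\end{proof}

\subsection{Jets at two points}

Let $t\geq1$, and let $\sigma_1,\dots,\sigma_{t(t+1)}$ be sections of a line bundle on a smooth surface. We denote by $\Wr(\sigma_1,\dots,\sigma_{t(t+1)})(x,y)$ the determinant of their jets of order less than $t$ at $x$ and at $y$. For a direction $v$ at $x$, let $I_{x,v}$ be the ideal of the corresponding subscheme of length two.

\begin{lemma}\label{wronskian}
The determinant $\Wr(\sigma_1,\dots,\sigma_{t(t+1)})$ vanishes along the diagonal to order at least $k_t=1^2+2^2+\dots+t^2$. Its term of order $k_t$ at $(x,v)$ is a nonzero multiple, independent of the $\sigma_i$, of the determinant of the classes of the $\sigma_i$ modulo $I_{x,v}^t$.
\end{lemma}

\begin{proof}
Take coordinates with $x=(0,0)$ and $I_{x,v}=(z_1^2,z_2)$, and let $y=(\lambda,0)$. Write a section as $\sum_l g_l(z_1)z_2^l$. Its jets at $x$ and $y$ consist of the jets of order less than $t-l$ of $g_l$ at $0$ and $\lambda$, for $0\leq l<t$. These are obtained from the remainder of $g_l$ modulo $z_1^{t-l}(z_1-\lambda)^{t-l}$ by a confluent Vandermonde matrix. The determinant of this matrix is a nonzero constant times $\lambda^{(t-l)^2}$. The remainders are holomorphic in $\lambda$, and at $\lambda=0$ they give the class of the section modulo $(z_1^2,z_2)^t$.
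\end{proof}

\begin{proposition}\label{two}
Suppose that $a$ is birational and that $K-\tau(G_1+G_2)$ is nef for some $(x_0,v_0)$ and some $\tau>0$. Then
\[
\delta\geq q\tau-\frac{K^2}{\tau}.
\]
\end{proposition}

\begin{proof}
By continuity we may replace $\tau$ by a slightly smaller rational number. Let $m$ be large and divisible, and put $t=\tau m$, $s=\tau^2m$ and $\psi=\psi_s$. Then $(m-1)K-(t+1)(G_1+G_2)$ is nef and big. The direct image of $\O(-tG_1-tG_2)$ is $I_{x_0,v_0}^t$, so by Kawamata--Viehweg vanishing the map
\[
H^0(X,mK+\psi(x_0))\to\O_X/I_{x_0,v_0}^t
\]
is onto. Choose $r_m-t(t+1)$ points $y_i\in X$ such that no nonzero element of its kernel vanishes at all of them.

\emph{Step 1: a divisor on $X\times X$.}
Let $\V=p_1^*\psi^*\mathcal E_m$, with fibre $H^0(X,mK+\psi(x))$ at $(x,y)$. Send a section to its jets of order less than $t$ at $x$ and $y$, together with its values at the $y_i$. This defines a map of vector bundles of rank $r_m$,
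\[
\V\to\mathcal J_1\oplus\mathcal J_2\oplus\bigoplus_i\mathcal N_i ,
\]
where the $\mathcal N_i$ are numerically trivial line bundles. Its determinant is a section $w$ of a line bundle $\LL$. Expand $w$ along the rows given by the $y_i$. By Lemma \ref{wronskian}, $w$ vanishes along $\Delta$ to order at least $k_t$, and by the choice of the $y_i$ the term of order $k_t$ is nonzero at $(x_0,v_0)$.

On $\Delta$, both $\mathcal J_1$ and $\mathcal J_2$ are filtered with quotients $S^l\Omega^1_X\otimes N$, for $0\leq l<t$, where $N\equiv mK-2s\theta$. Lemma \ref{picard} gives
\begin{equation}\label{class}
\LL|_\Delta\equiv2\binom{t+1}3K+t(t+1)(mK-2s\theta)+\bigl(m-\tfrac12\bigr)s^2\theta .
\end{equation}

\emph{Step 2: deformability.}
Fix, independently of $m$, a line bundle $H$ on $\Xb$ and a nonzero section $h$ whose germ at each singular point $p$ lies in $\mathfrak c_pH$. We claim that $w'=h(x)h(y)w$ is deformable.

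Fix $p$. The map $\psi$ sends $\Gamma$ to a point $\alpha_0\in\hat A$. Trivialize $H$ near $p$, the Poincar\'e bundle near $(\bar a(p),\alpha_0)$ and $\mathcal E_m$ near $\alpha_0$. The $\mathcal N_i$ are also trivial near $\Gamma\times\Gamma$. There $\LL$ becomes $\O(eK)\boxtimes\O(eK)$, with $e=\binom{t+1}3+m\binom{t+1}2$. The germs of its sections along $\Gamma\times\Gamma$ form a finitely generated module $M$ over the local ring $(R',\mathfrak m)$ of $\Xb\times\Xb$ at $(p,p)$. Let $M_0\subset M$ be generated by the determinants
\begin{equation}\label{gens}
\Wr(\sigma_1,\dots,\sigma_{t(t+1)}),\qquad\sigma_i\in\HH^0(\O_U(mK)).
\end{equation}
By Lemma \ref{extend} the $\sigma_i$ extend to $\U$. Taking relative jets, we extend each determinant \eqref{gens} to a section of $\tilde\LL=\omega_{\U/\mathbb{D}}^{\otimes e}\boxtimes\omega_{\U/\mathbb{D}}^{\otimes e}$. This extension lies in $\tilde I^{k_t}\tilde\LL$, by Lemma \ref{wronskian} applied to each fibre.

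The expansion of Step 1 writes $w$ as an $R'$-linear combination of determinants of the form \eqref{gens}, except that the $\sigma_i$ depend holomorphically on a parameter $\alpha\in\hat A$, for which one then substitutes $\psi(x)$. Taylor expansion at $\alpha_0$ shows that $w\in M_0+\mathfrak m^lM$ for all $l$. By Krull's theorem $w\in M_0$. So $w=\sum c_iw_i$, with $c_i\in R'$ and $w_i$ as in \eqref{gens}. Modulo $\bar I^j$, each $h(x)h(y)c_i$ is an element of $\mathfrak c_p\otimes\mathfrak c_p$, and such elements extend to $\U\times_{\mathbb{D}}\U$. This proves the claim.

\emph{Step 3: conclusion.}
Proposition \ref{diag}, applied to $w'$, gives
\[
k_ts_2+K\cdot\LL|_\Delta+2K\cdot\pi^*H\geq0 .
\]
Substitute \eqref{class}, divide by $m^3$ and let $m\to\infty$. We obtain
\[
\tfrac13\tau^3(s_2+K^2)+\tau^2K^2-\tau^4q\geq0 .
\]
Since $s_2+K^2=3\delta$, this is the assertion.
\end{proof}

\section{Proof of Theorem \ref{main}}

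We first treat a birational Albanese map, and then argue by induction on its degree.

\begin{lemma}\label{birational}
Theorem \ref{main} holds if $a$ is birational. In this case we also have $K^2\geq2n^2$.
\end{lemma}

\begin{proof}
\emph{Case 1: $\phi^2<\frac78K^2$.}
Choose a fibration of genus $g$ with $2g-2=\phi$, and let $b$ be the genus of its base. By hypothesis $b\leq q/2$. So \eqref{beau} gives $\phi\geq n$ and $2(b-1)\geq2n-\phi$. By Lemma \ref{seshadri} and Proposition \ref{one},
\[
K^2\geq\phi(3n-\phi),\qquad\text{and also}\quad K^2>\phi^2 .
\]
The first inequality gives $K^2\geq2n^2$ when $\phi\leq2n$, and the second gives it otherwise.

By Theorem \ref{known}(2) we have $s_2\geq4(g-1)(b-1)$; for $b\leq1$ this follows from $s_2\geq0$. Hence $s_2\geq\phi(2n-\phi)$. If $\phi\geq\frac32n$, then $3\delta=K^2+s_2>2n\phi\geq3n^2$. If $n\leq\phi<\frac32n$, then
\[
3\delta\geq\phi(5n-2\phi)=3n^2+(\phi-n)(3n-2\phi)\geq3n^2 .
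\]
Equality forces $\phi=n$, hence $g=b=q/2$. Then $X$ is a product, by the equality case of \eqref{beau}.

\emph{Case 2: $\phi^2\geq\frac78K^2$.}
We show that $\delta>n^2$. Lemma \ref{seshadri} applies with $\varepsilon^2=\frac78K^2$ and $\tau^2=\frac{15}{32}K^2$. Propositions \ref{one} and \ref{two} become
\begin{equation}\label{both}
K^2\geq\tfrac{56}{25}n^2,\qquad\delta\geq\bigl(n-\tfrac2{15}\bigr)\sqrt{\tfrac{15}{32}K^2}.
\end{equation}
For $n\geq6$ these give $\delta\geq\frac{44}{45}\sqrt{\frac{21}{20}}\,n^2>n^2$.

For $n=5$ they give $K^2\geq56$ and $\delta>24$. If $\delta=25$, then $K^2$ is odd. So $K^2\geq57$, and \eqref{both} gives $\delta>25$, a contradiction.

For $n=1,2,3,4$ we have $K^2\geq6,9,21,36$ respectively, by $K^2\geq6\chi$ in the first case and by \eqref{both} in the others. Adding $s_2\geq4(n-1)$ gives $3\delta\geq6,13,29,48$. The last bound is strict, because a product of curves of genera $2$ and $4$ has $K^2=24$. In each case $3\delta>3n^2$.
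\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Products of two curves of genus $q/2$ give equality, by Example \ref{exprod}. Let $d$ be the degree of $a$ onto its image. We use induction on $d$. In view of Lemma \ref{birational}, it remains to prove that $\delta>n^2$ when $d\geq2$.

Let $T$ be the smooth minimal model of $a(X)$. It has irregularity $q$ and a birational Albanese map. It has no fibration over a curve of genus greater than $q/2$, since such a fibration would induce one on $X$. If $T$ were not of general type then, as $q\geq3$, it would be elliptic over a curve of genus $q-1>q/2$. So $T$ is of general type, and Lemma \ref{birational} gives
\[
\delta(T)\geq n^2,\qquad K_T^2\geq2n^2 .
\]

Suppose that $a$ is composed with an involution, and let $Y$ be the minimal model of the quotient. Since $X$ dominates $Y$ and $Y$ dominates $T$, the surface $Y$ satisfies the hypotheses of the theorem with the same $q$. Its Albanese map has smaller degree. By \eqref{double} and induction, $\delta\geq2\delta(Y)\geq2n^2$.

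Otherwise $d\geq3$, and $K^2\geq\frac92\chi$ by Theorem \ref{known}(1); that is, $K^2\leq9\delta$. Assume that $\delta\leq n^2$. Put $Q=dK_T^2$ and let $u,v$ be as in Theorem \ref{known}(3). From $2dn^2\leq Q\leq K^2\leq9n^2$ we get $d\leq4$ and
\[
u\leq K^2-Q\leq3n^2\leq Q/2,\qquad v\leq2u\leq Q .
\]
Hence $4(\chi-d\chi(\O_T))\leq\frac32u\leq\frac32(K^2-Q)$, and so
\[
\delta\geq d\,\delta(T)-\tfrac12(K^2-Q)\geq3n^2-\tfrac32n^2>n^2 .
\]
This contradiction completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{lines}]
The function $4(g-1)(q-g-1)=n^2-(q-2g)^2$ is strictly increasing for $g\leq q/2$, with maximum $n^2$. By Theorem \ref{main} we may therefore assume that $X$ has a fibration over a curve of genus $b>q/2$. Let $g'\geq g$ be its genus. If $g'\geq q/2$, then \eqref{fib} gives $\delta>n^2$. Otherwise \eqref{beau} and \eqref{fib} give
\[
\delta\geq4(g'-1)(q-g'-1)\geq4(g-1)(q-g-1).
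\]
Equality forces $g'=g$ and $b=q-g$, so $X$ is a product. The converse is Example \ref{exprod}.
\end{proof}

\section{Proof of Theorem \ref{near}}

We begin with the fibrations of type $(E,2)$. The following lemma is implicit in \cite{Co}. We include a proof to show that \eqref{slope} plays no role in it.

\begin{lemma}\label{typetwo}
If $X$ has a fibration of type $(E,2)$, then its canonical model is a double cover as in Theorem \ref{near}(1). Every such double cover has $\delta=4n$.
\end{lemma}

\begin{proof}
Let $C$ be the base, of genus $q-1$. The double covers of $E$ by the fibres define an involution of $X$, and $a$ is composed with it. The minimal model $Y$ of the quotient is an elliptic surface over $C$ of maximal Albanese dimension. So its only singular fibres are multiples of smooth curves, and its fibres map onto translates of a fixed elliptic curve in $A$.

The branch divisor $R\in|2L|$ has degree $2$ on the fibres, so $L$ has degree $1$. Hence there are no multiple fibres, and $L$ is linearly equivalent to a section plus the pull-back of a divisor $D$ on $C$. Taking this section as the origin gives $Y\simeq C\times E$. Since $R$ is effective, $\deg D\geq0$.

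Let $z_1,z_2$ be local coordinates on $C$ and along the fibres. At a singular point, the reduced divisor $R$ can be written as $z_1z_2=0$, $z_2^2=z_1^l$ or $z_1(z_2^2-z_1^l)=0$. These singularities are negligible. As $K_Y+L$ is ample, the double cover is the canonical model of $X$. For any such cover, \eqref{double} is an equality and reads $\delta=K_Y\cdot R=4n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{near}]
We first list the possibilities for a fibration $f$ of genus $2$ on $X$. By \eqref{beau} its base has genus $q-2$ or $q-1$. In the first case $X$ is a product and $\delta=4n-4$. In the second, $f$ has a type $(E,d)$. If $d=2$, then $\delta=4n$ by Lemma \ref{typetwo}. If $d\geq3$, Theorem \ref{xiao} and \eqref{fib} give
\begin{equation}\label{modular}
\delta=4n+\bigl(3-\tfrac6d\bigr)\chi_f,\qquad\chi=n+\chi_f,\qquad\chi_f\geq1 .
\end{equation}
For $d=3$, the number $\chi_f$ is the degree of a map from a curve of genus $q-1$ to $\mathbb{P}^1$, so it is at least $2$. Thus $\delta\geq4n+2$ for all $d\geq3$.

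\emph{Part 1.} Let $n\geq5$ and $\delta\in\{4n,4n+1\}$. Then $\delta<n^2$, so by Theorem \ref{main} there is a fibration, of genus $g$ say, over a curve of genus $b$ with $2(b-1)\geq n+1$. If $g\geq3$, \eqref{fib} gives $\delta\geq4n+4$. So $g=2$. By the list above, the fibration has type $(E,2)$ and $\delta=4n$. Lemma \ref{typetwo} and Example \ref{exxiao} complete the proof.

\emph{Part 2.} Let $n\geq9$ and $4n<\delta<8n$. Again $\delta<n^2$, and there is a fibration of genus $g$ over a curve $B$ of genus $b$ with $2(b-1)>n$. By \eqref{beau} and \eqref{fib}, $g\geq5$ would give $\delta>8n$, and $g=4$ would give $\delta\geq12(n-3)\geq8n$. So $g\leq3$.

If $g=2$, we are in the situation of \eqref{modular}. Then $\chi_f\leq\delta-4n<4n$, and
\[
5K^2-28\chi=5\delta-8\chi\geq3(4n-\chi_f)>0 .
\]

If $g=3$, then \eqref{fib} gives $b-1<n$, so $b$ is $q-2$ or $q-3$. The image in $A$ of a general fibre generates an abelian variety of dimension $q-b\geq2$, and therefore has geometric genus at least $2$. Since $a$ separates the fibres, there are two cases. Either $a$ is birational, and $K^2\geq6\chi$ by Theorem \ref{known}(2). Or the general fibre is an \'etale double cover of the normalization $F$ of its image, which has genus $2$. Then $a(X)$ is birational to $B\times F$ by \eqref{beau}, and $X$ is a double cover of $B\times F$ branched over a union of fibres. This gives $K^2=8\chi$.

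In all cases $K^2>\frac{28}5\chi$. The constant is optimal by Example \ref{exxiao}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ar} S.~Ju.~Arakelov, \emph{Families of algebraic curves with fixed degeneracies}, Izv. Akad. Nauk SSSR Ser. Mat. 35 (1971), 1269--1293.

\bibitem{BPS} M.~\'A.~Barja, R.~Pardini, L.~Stoppino, \emph{Surfaces on the Severi line}, J. Math. Pures Appl. 105 (2016), 734--743.

\bibitem{BHPV} W.~Barth, K.~Hulek, C.~Peters, A.~Van de Ven, \emph{Compact complex surfaces}, 2nd ed., Springer, 2004.

\bibitem{Ba} F.~Bastianelli, \emph{Remarks on the nef cone on symmetric products of curves}, Manuscripta Math. 130 (2009), 113--120.

\bibitem{Be} A.~Beauville, \emph{L'in\'egalit\'e $p_g\geq2q-4$ pour les surfaces de type g\'en\'eral}, appendix to a paper of O.~Debarre, Bull. Soc. Math. France 110 (1982), 319--346.

\bibitem{BO} F.~Bogomolov, B.~de Oliveira, \emph{Stein small deformations of strictly pseudoconvex surfaces}, Contemp. Math. 207 (1997), 25--41.

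\bibitem{Co} F.~Conti, \emph{Surfaces close to the Severi lines}, Math. Nachr. 295 (2022), 71--88.

\bibitem{DL} J.~Du, S.~Ling, \emph{A Severi type inequality for surfaces with birational Albanese morphism}, arXiv:2612.21410 (cited in \cite{DLL} as joint work with Z.~Jiang and X.~L\"u).

\bibitem{DLL} J.~Du, S.~Ling, X.~L\"u, \emph{The Noether inequality for surfaces with maximal Albanese dimension}, arXiv:2612.46764.

\bibitem{EL} L.~Ein, R.~Lazarsfeld, \emph{Seshadri constants on smooth surfaces}, Ast\'erisque 218 (1993), 177--186.

\bibitem{En} I.~Enoki, \emph{Stability and negativity for tangent sheaves of minimal K\"ahler spaces}, Lecture Notes in Math. 1339, Springer, 1988, 118--126.

\bibitem{HL} D.~Huybrechts, M.~Lehn, \emph{The geometry of moduli spaces of sheaves}, 2nd ed., Cambridge University Press, 2010.

\bibitem{HK} J.-M.~Hwang, J.~Keum, \emph{Seshadri-exceptional foliations}, Math. Ann. 325 (2003), 287--297.

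\bibitem{KS} K.~Knorr, M.~Schneider, \emph{Relativexzeptionelle analytische Mengen}, Math. Ann. 193 (1971), 238--254.

\bibitem{KSS} A.~L.~Knutsen, W.~Syzdek, T.~Szemberg, \emph{Moving curves and Seshadri constants}, Math. Res. Lett. 16 (2009), 711--719.

\bibitem{La} H.~B.~Laufer, \emph{Versal deformations for two-dimensional pseudoconvex manifolds}, Ann. Scuola Norm. Sup. Pisa (4) 7 (1980), 511--521.

\bibitem{LZ} X.~Lu, K.~Zuo, \emph{On Severi type inequalities for irregular surfaces}, Int. Math. Res. Not. (2019), 231--248.

\bibitem{Ma} M.~Manetti, \emph{Surfaces of Albanese general type and the Severi conjecture}, Math. Nachr. 261--262 (2003), 105--122.

\bibitem{MP} M.~Mendes Lopes, R.~Pardini, \emph{Severi type inequalities for irregular surfaces with ample canonical class}, Comment. Math. Helv. 86 (2011), 401--414.

\bibitem{Pa} R.~Pardini, \emph{The Severi inequality $K^2\geq4\chi$ for surfaces of maximal Albanese dimension}, Invent. Math. 159 (2005), 669--672.

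\bibitem{Vo} P.~Vojta, \emph{Mordell's conjecture over function fields}, Invent. Math. 98 (1989), 115--138.

\bibitem{X1} G.~Xiao, \emph{Surfaces fibr\'ees en courbes de genre deux}, Lecture Notes in Math. 1137, Springer, 1985.

\bibitem{X2} G.~Xiao, \emph{Fibered algebraic surfaces with low slope}, Math. Ann. 276 (1987), 449--466.

\end{thebibliography}

\end{document}
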